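\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S}
\newcommand{\E}{\mathcal E}
\newcommand{\Hor}{\mathcal H}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[3-d $m$-quasi Einstein manifolds and black strings]{Three dimensional $m$-quasi Einstein manifolds with non-degenerate Ricci tensor and the conical limit of black strings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every integer $m\ge2$ we construct a connected family of complete three dimensional $m$-quasi Einstein manifolds with $\lambda=0$ and three distinct Ricci eigenvalues. It branches off from one of the metrics classified by Kim and Shin, and continues until a neck pinches. The associated Ricci flat warped products are the non-uniform black strings of general relativity. We prove that they degenerate to a Ricci flat space with exactly one singular point, whose tangent cone is the cone over $\Sp^2\times\Sp^m$. This establishes the black string side of Kol's conifold conjecture in every dimension at least five.

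The a priori estimates come from a maximum principle which shows that the Codazzi tensor of Kim and Shin is definite.
\end{abstract}

\maketitle

\section{Introduction}

Let $m\ge 2$ be an integer. A Riemannian manifold $(M,g)$ with a positive function $w=e^{-f/m}$ is $m$-quasi Einstein ($m$-QE for short) if, for a constant $\lambda$,
\begin{equation}\label{qe}
\nabla dw=\frac wm(Rc-\lambda g).
\end{equation}
Then $\mu=w\Delta w+(m-1)|\nabla w|^2+\lambda w^2$ is constant \cite{KK}, and $g_E=g+w^2g_F$ is Einstein for any $m$-dimensional fiber with $Rc_{g_F}=\mu g_F$. Gradient Ricci solitons are the formal limit $m=\infty$.

Kim and Shin \cite{KS} classified the three dimensional $m$-QE manifolds with a repeated Ricci eigenvalue. One wants to know which complete manifolds lie outside their list. For $\lambda<0$ one can vary the conformal infinity as in \cite{GrL}; see also \cite{De} for symmetry breaking in that setting. For $\lambda=0$ there is no such source of examples. The corresponding steady solitons have nonnegative curvature \cite{Ch}, and much is known about them \cite{Br,La}. For finite $m$ the known examples, such as those of \cite{Be,Bo,KS}, come from ordinary differential equations.

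We take $\lambda=0$, $\mu=m-1$ and $F=\Sp^m$. Define $r(t)$ and $A(t)$ by
\[
r''=\tfrac{m-1}2r^{-m},\quad r(0)=1,\quad r'(0)=0,\qquad A=r'=\sqrt{1-r^{1-m}}\quad(t\ge0).
\]
On $M=\R^2\times\Sp^1$, with polar coordinates $(t,\theta)$ and $z\in\R/2\pi\mathbb Z$, consider
\begin{equation}\label{ans}
g=e^{2\eta}\big(e^{2mu}dt^2+k^{-2}dz^2\big)+A^2d\theta^2,\qquad w=re^u.
\end{equation}
Here $k>0$ is a constant and $u,\eta$ are functions of $(t,z)$ which tend to zero as $t\to\infty$. The period of $\theta$ is chosen to make $g$ smooth along the \emph{horizon} $\Hor=\{t=0\}$. This form of metric is due to Harmark and Obers \cite{HO}. For $u=\eta=0$ it is the space (i-3) of \cite[Proposition 7.5]{KS}, and $g_E$ is the \emph{uniform black string}, the product of a circle with the Riemannian Schwarzschild metric. In general, changing the sign of $A^2d\theta^2$ in a Ricci flat $g_E$ gives a static vacuum black hole of dimension $m+3$ with horizon $\Sp^1\times\Sp^m$.

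Gregory and Laflamme \cite{GL} found that long uniform strings are unstable; a proof in dimension five is in \cite{Co}. Non-uniform strings issuing from the threshold of instability were computed perturbatively by Gubser \cite{Gu} and numerically by Wiseman \cite{Wi}. In 2002 Kol \cite{Ko} conjectured that this branch pinches off at a singularity modelled on the Ricci flat cone over $\Sp^2\times\Sp^m$, where it meets a branch of black holes with spherical horizon. There is strong evidence from numerics and from expansions in large dimension \cite{KW,KA,EL}. To our knowledge, even the existence of non-uniform vacuum strings had not been proved.

Call $\varepsilon=\min_\Hor w/\max_\Hor w$ the \emph{neck ratio}. Our results are the following.

\begin{thm}\label{main1}
For every $m\ge2$ there are a number $k_*>0$ and a connected set $\mathcal C$ of triples $(k,u,\eta)$, containing $(k_*,0,0)$, with the following properties. Every other element of $\mathcal C$ defines by \eqref{ans} a smooth complete $m$-QE manifold with $\lambda=0$ and $\mu=m-1$, and for these elements:
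\begin{enumerate}
\item $u_z<0$ for $t\ge0$, $0<z<\pi$, and $u,\eta$ are even in $z$.
\item The neck ratio takes every value in $(0,1)$.
\item There are three distinct Ricci eigenvalues on an open dense set. The sum of any two is positive everywhere, and the smallest is negative somewhere.
\end{enumerate}
\end{thm}

The topology is that of the weighted H\"older space of Section 3.

\begin{thm}\label{main2}
Take any sequence in $\mathcal C$ with $\varepsilon\to0$. Rescale the Ricci flat manifolds $(M\times\Sp^m,g_E)$ so that $\max_\Hor w=1$, and choose base points over $\Hor$. Then a subsequence converges without collapse, in the pointed Gromov--Hausdorff sense, to a space $Y$ such that:
\begin{enumerate}
\item $Y$ has exactly one singular point. Away from it $Y$ is Ricci flat and the convergence is smooth.
\item Every tangent cone at that point is
\[
ds^2+s^2\Big(\frac1{m+1}\,g_{\Sp^2}+\frac{m-1}{m+1}\,g_{\Sp^m}\Big).
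\]
The $\theta$-circle acts by rotating $\Sp^2$, so the horizon becomes a double cone.
\item Outside a compact set $Y$ is, up to scale, again given by \eqref{ans}, with $0<k<\infty$ and $u,\eta=O(r^{-3/4})$.
\end{enumerate}
\end{thm}

These theorems prove the part of Kol's conjecture which concerns black strings. We do not treat the black holes on the other side of the transition, and we do not claim that $Y$ is independent of the subsequence.

The proof uses global bifurcation with a preserved monotonicity, as in the theory of the extreme Stokes wave \cite{AFT}. Two facts make this possible. First, $u_z$ satisfies a scalar elliptic equation, although the Einstein equation is a system. This preserves monotonicity and bounds the length of the horizon. Second, the Codazzi tensor of \cite{KS} is definite. This gives $|Rm|\le Cw^{-2}$ and rules out critical points of $w$ off the horizon. It replaces the Hamilton--Ivey estimate, whose literal analogue fails for every finite $m$ by Theorem \ref{main1} (3).

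In Section 2 we determine the sign of the Codazzi tensor. In Section 3 we reduce \eqref{qe} to an elliptic system, which we linearize in Section 4. Section 5 treats monotone solutions and Section 6 their compactness. In Section 7 we study the singular limit and finish the proofs. Constants $c,C>0$ may change from line to line.

\section{The Codazzi tensor when $\lambda=0$}

In this section $(M,g,w)$ is any three dimensional $m$-QE manifold with $\lambda=0$ and $\mu=m-1$. Put $N=m+2$ and
\begin{gather*}
v=\nabla\log w,\quad h=\frac{\nabla dw}{w},\quad \tau=w^{-2}-|v|^2,\quad T=\frac{mN}2\tau,\\
P=m\Big(\frac TNg-h\Big),\quad B=w^{m+1}P,\quad U=w^NT,\quad L=\Delta-N\nabla_v .
\end{gather*}
We have $Rc=mh$ and $\tr h=(m-1)\tau$, so $\tr P=T$. Let $e_i$ be orthonormal eigenvectors of $P$ with eigenvalues $p_1\le p_2\le p_3$. The sectional curvatures are
\begin{equation}\label{sec}
K_{ij}=p_l-T/N,\qquad \{i,j,l\}=\{1,2,3\}.
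\end{equation}
By \cite[Lemma 2.2]{KS}, $-B=w^{m+1}\big(Rc-\frac{mR}{2(m-1)}g\big)$ is a Codazzi tensor, that is, $\nabla B$ is totally symmetric.

From $\nabla\tau=-2(h+\tau)v$ we get
\begin{equation}\label{grad}
\nabla T=N(P-T)v,\qquad \nabla\tr B=(NB-\tr B)v,\qquad \nabla U=NB\nabla w.
\end{equation}
Since $\operatorname{div}B=d\tr B$, the last formula gives $LU=Nw(\langle B,h\rangle-|v|^2\tr B)$. Hence
\begin{equation}\label{LU}
LU=Nw^N\Big(\frac{T^2-|P|^2}m-\frac T{w^2}\Big),\qquad
\Delta T+N\nabla_vT=\frac{(2-m)T^2-N|P|^2}{m}.
\end{equation}

\begin{lemma}\label{barrier}
Let $b=w^{m+1}p_1$. Near any point $x$ there is a smooth function $\hat b\ge b$ such that, at $x$, we have $\hat b=b$ and
\[
L\hat b+4v_1\nabla_1\hat b=w^{m+1}\big(Z+2(m-1)v_1^2p_1\big),
\]
where $v_1=\langle v,e_1\rangle$ and
\[
Z=p_1\Big(2T-(m-1)\tau-\frac{2(m+1)}mp_1\Big)-2p_2p_3.
\]
\end{lemma}

\begin{proof}
Put $y=Np_1-T$. The Ricci identity for a Codazzi tensor gives
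\[
(\Delta B)_{11}=\nabla_1\nabla_1\tr B+w^{m+1}\sum_{j=2,3}K_{1j}(p_1-p_j).
\]
Differentiating \eqref{grad} and using the symmetry of $\nabla B$,
\[
\nabla_1\nabla_1\tr B=N\nabla_vB_{11}+w^{m+1}y\,(h_{11}-2v_1^2).
\]
With \eqref{sec} these give $(LB)_{11}=w^{m+1}(Z-2yv_1^2)$.

Extend $e_1$ to a unit field $E$ with $\nabla_1E=0$ and $\nabla_jE=v_1e_j$ at $x$ for $j=2,3$. Let $\hat b=B(E,E)$. At $x$ we have $\nabla\hat b=\nabla B_{11}$ and
\[
L\hat b=(LB)_{11}+4v_1(\nabla_2B_{12}+\nabla_3B_{13})+2w^{m+1}v_1^2(T-3p_1).
\]
Finally $\nabla_2B_{12}+\nabla_3B_{13}=\nabla_1\tr B-\nabla_1\hat b=w^{m+1}yv_1-\nabla_1\hat b$. Adding the terms proves the formula.
\end{proof}

\begin{prop}\label{sign}
Suppose that $M$ is complete, and that $w\to\infty$ and $|P|=O(w^{-5/2})$ at infinity. Then $T>0$ and $P\ge0$. If $P$ is singular at one point, then it has rank one everywhere.
\end{prop}

\begin{proof}
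By \eqref{LU}, $T$ is a supersolution. It tends to zero at infinity and is positive at the minimum of $w$. So $T>0$.

We first estimate $U$ and $b$ for large $w$. There $w|v|\to1$, and
\[
w^{2-\alpha}Lw^\alpha=\alpha(\alpha-N-1)+o(1).
\]
For the operator $L+(N-\frac14)w^{-2}$, the functions $U$ and $w^2$ are supersolutions and $w^{1/2}$ is a subsolution. The minimum principle for $(U-cw^{1/2})/w^2$ gives $U\ge cw^{1/2}$.

Where $p_1<0$ we have $Z/p_1\ge-C|P|=o(w^{-2})$. With $\xi=w^2v_1^2\in[0,1]$, Lemma \ref{barrier} gives
\[
w^2(L+4v_1\nabla_1)\hat b/\hat b\ge2(m-1)\xi-o(1).
\]
The same expression for $w^\alpha$ is $\alpha(\alpha-m-3)+4\alpha\xi+o(1)$. This is strictly smaller if $0<\alpha\le m-1$, as one checks at $\xi=0$ and $\xi=1$. So for large $w$ the ratio $-b/(w^{1/4}+\delta w^{m-1})$ has no positive local maximum, for any $\delta>0$. It tends to zero at infinity. Letting $\delta\to0$ we get $-b\le Cw^{1/4}$.

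Suppose now that $b<0$ somewhere. Then $-b/U$ attains a positive maximum. At that point $L\hat b/\hat b\le LU/U$, and $v_1\nabla_1\hat b/\hat b=Np_1v_1^2/T\le0$ by \eqref{grad}. Thus $Z/p_1\le LU/U$. Put $\beta=-p_1>0$. Since $(m-1)\tau<Nw^{-2}$, we obtain
\[
0>2T+\frac{2(m+1)}m\beta+\frac{2p_2p_3}\beta-\frac{NT}m+\frac{N|P|^2}{mT}.
\]
If $p_2\ge0$, then $|P|^2\ge T^2/2$ and the right side is at least $(2-\frac N{2m})T>0$. If $p_2<0$, then $T+\beta<p_3\le T+2\beta$. Hence $2p_2p_3/\beta\ge-2T-4\beta$ and $|P|^2\ge T^2+2\beta T$, and the right side is at least $6\beta/m>0$. Both cases are impossible, so $P\ge0$.

Lemma \ref{barrier} now gives $\Delta b\le C(b+|\nabla b|)$ locally, in the barrier sense. If $b$ vanishes at a point, then $b\equiv0$ by the strong maximum principle. Each $\hat b$ then has a minimum at its base point, and the lemma yields $p_2p_3=0$.
\end{proof}

\section{The equations for $u$ and $\eta$}

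Put $\rho=Ar^m$, $H=\rho'/\rho$ and $D=\partial_t^2+H\partial_t$. The operator $D$ is the Laplacian of the Schwarzschild metric on radial functions. Thus $t=0$ consists of interior points for all the elliptic equations below. We note that
\[
D\log A=0,\qquad D\log r=(m-1)r^{-2},\qquad \rho''=m(m-1)r^{-2}\rho,\qquad\rho'>0.
\]

We use functions $f(t,z)$ which are even in both variables, and the H\"older norms of the uniform string with $k=1$. Write $f=\bar f(t)+\tilde f$, where $\bar f$ is the mean in $z$. Define Banach spaces
\begin{align*}
\E^0&=\{f:\ r^{5/2}f\in C^{0,1/2}\},\\
\E^2&=\{f:\ r^{5/2}\tilde f\in C^{2,1/2},\ \ r^{j+1/2}\nabla^j\bar f\in C^{0,1/2}\text{ for }j=0,1,2\}.
\end{align*}
The following expressions define a smooth map $\mathcal F:(0,\infty)\times(\E^2)^2\to(\E^0)^2$:
\begin{align*}
\mathcal F_1&=Du+k^2(e^{2mu}u_z)_z-(m-1)r^{-2}\big(e^{2\eta+2(m-1)u}-1\big),\\
\mathcal F_2&=D\eta+k^2e^{2mu}\big(\eta_{zz}+2mu_{zz}+m(m+1)u_z^2\big).
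\end{align*}
A zero of $\mathcal F$ will be called a \emph{solution}. The system is triangular and elliptic, so solutions are smooth. A solution independent of $z$ has $\eta=0$ and then $u=0$, by the maximum principle. We call it \emph{uniform}.

Let $X=M\times\Sp^m$. Let $\Sigma=\{t\ge0\}\times\Sp^1$ be the orbit surface, with metric $g_\Sigma$ and Gauss curvature $K$. The Ricci tensor $Rc_E$ of $g_E$ has the eigenvalue $-\Delta_E\log A$ along $\partial_\theta$ and $(m-1)w^{-2}-\Delta_E\log w$ along $\Sp^m$. On $T\Sigma$ it equals
\begin{equation}\label{ricS}
Kg_\Sigma-\nabla dA/A-m\nabla dw/w .
\end{equation}
For functions on $\Sigma$ we have $e^{2\eta+2mu}\Delta_Ef=Df+k^2(e^{2mu}f_z)_z$. So $\log A$ is always harmonic. The Ricci curvatures in the directions of $\Sp^m$ and of $\partial_z$ are $-e^{-2\eta-2mu}\mathcal F_1$ and $-e^{-2\eta-2mu}\mathcal F_2$. Also
\begin{equation}\label{mixed}
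-Rc_E(\partial_t,\partial_z)=mu_{tz}+m\Big(\frac{r'}r+u_t-\eta_t\Big)u_z-(H+mu_t)(\eta+mu)_z .
\end{equation}
As in \cite{Wi}, the Bianchi identity supplies the missing equations.

\begin{lemma}\label{red}
Every solution defines a smooth complete $m$-QE manifold with $\lambda=0$ and $\mu=m-1$.
\end{lemma}

\begin{proof}
The only components of $Rc_E$ which may be nonzero are given by $\mathcal X=\rho^2Rc_E(\partial_t,\partial_t)$ and $\mathcal Y=\rho\, Rc_E(\partial_t,\partial_z)$. The contracted Bianchi identity reads
\[
\mathcal X_z=2\rho\,\mathcal Y_t,\qquad \mathcal X_t=-2k^2\rho\,(e^{2mu}\mathcal Y)_z .
\]
Hence $D\mathcal Y+k^2(e^{2mu}\mathcal Y)_{zz}=0$. By \eqref{mixed}, $\mathcal Y$ is smooth, even in $t$, odd in $z$, and of polynomial growth. By Kato's inequality, $I(t)=\int_0^\pi|\mathcal Y|\sin z\,dz$ satisfies $DI\ge cI$ weakly. For small $c'$ the function $\cosh c't$ is a supersolution of $D-c$, and comparison with its small multiples gives $I=0$.

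So $\mathcal Y=0$, and $\mathcal X$ is a constant, which vanishes at $t=0$. Letting $t\to0$ in \eqref{mixed} shows that $\eta+mu$ is a constant $\nu_0$ on $\Hor$. The metric is smooth when $\theta$ has period $4\pi e^{\nu_0}/(m-1)$. It is complete because $u,\eta$ are bounded.
\end{proof}

From now on we write $a=\nabla\log A$ and $W=|\nabla w|^2$.

\begin{lemma}\label{geom}
Every solution has the following properties.

{\rm (i)} $P>0$, and the sum of any two Ricci eigenvalues of $g$ is positive.

{\rm (ii)} $W<1$ and $|\nabla^jRm_{g_E}|\le C_jw^{-2-j}$, with $C_j$ depending only on $m,j$.

{\rm (iii)} Neither $w$ nor $Aw^m$ has a critical point in $\Sigma\setminus\Hor$.
\end{lemma}

\begin{proof}
As $u,\eta\in\E^2$, both $h$ and $\tau$ are $O(r^{-5/2})$. So Proposition \ref{sign} applies. Suppose $P$ has rank one. On the closed geodesic $\Hor$ the two normal eigenvalues agree, so they vanish. Then $h=T/N-T/m<0$ in the direction of $\Hor$, which is impossible at the minimum of $w|_\Hor$. Thus $P>0$, and $h_{ii}+h_{jj}>2T/N-T/m\ge0$ for $i\ne j$.

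Since $T>0$, we have $W<1$. The curvature of $g_E$ is given by \eqref{sec}, $h$ and $\tau$, so it is bounded by $CT\le Cw^{-2}$. Interior estimates for Einstein metrics on balls of radius $w/2$ give (ii).

For (iii), note that $\partial_\theta$ is an eigenvector of $h$ with eigenvalue $\langle a,v\rangle$. At a critical point of $w$ off $\Hor$ this eigenvalue is zero, so $h>0$ on $T\Sigma$ by (i).

At a critical point of $Aw^m$ we have $a=-mv$. The eigenvalue of $P$ along $\partial_\theta$ is then $mT/N+m^2|v|^2$. It is less than $T$, so $m|v|^2<2T/(mN)$. By \eqref{ricS} and \eqref{sec},
\[
\nabla d\log(Aw^m)=Kg_\Sigma-a\otimes a-m\,v\otimes v\ge\Big(\frac{(m-1)T}N-m|v|^2\Big)g_\Sigma>0 .
\]

So, for either function, each critical point off $\Hor$ is a sink of the downward gradient flow on $\Sigma$. Both functions are proper and increase away from $\Hor$ in a collar; for $w$ this follows from (i). The basins of $\Hor$ and of the sinks are therefore disjoint open sets covering $\Sigma$. Since $\Sigma$ is connected, there are no such sinks.
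\end{proof}

Put $q=u_z$. Differentiate $\mathcal F_1=0$ in $z$, and eliminate $\eta_z$ by the vanishing of \eqref{mixed}. This gives the scalar equation
\begin{equation}\label{q}
Dq+k^2(e^{2mu}q)_{zz}=\frac{2(m-1)e^{2\eta+2(m-1)u}}{r^2(H+mu_t)}\Big(mq_t-\Big(\frac{A'}A+m\eta_t\Big)q\Big).
\end{equation}
Its right side has regular coefficients near $t=0$ and for large $t$. They are also regular near every zero of $q$, because $d\log(Aw^m)=(H+mu_t)dt+mq\,dz$ does not vanish.

\section{The linearized equations}

Let $\mathcal L_k$ be the derivative of $\mathcal F$ in $(u,\eta)$ at $(k,0,0)$. Its components are
\[
Du+k^2u_{zz}-2(m-1)r^{-2}(\eta+(m-1)u),\qquad D\eta+k^2(\eta+2mu)_{zz}.
\]

\begin{lemma}\label{fred}
The derivative of $\mathcal F$ in $(u,\eta)$ is everywhere Fredholm of index zero.
\end{lemma}

\begin{proof}
On functions of $t$ alone, $D:\E^2\to\E^0$ is invertible by integration, since $0<\frac12<m-1$. So is $D-2(m-1)^2r^{-2}$, by the continuity method with the barrier $-D^{-1}r^{-5/2}$. Hence $\mathcal L_k$, which is triangular on such functions, is invertible there.

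On functions of mean zero, $D+k^2\partial_z^2$ has spectrum in $(-\infty,-k^2]$ and an exponentially decaying Green kernel. So it is invertible for every polynomial weight. The term containing $r^{-2}$ is compact on these functions, and the rest of $\mathcal L_k$ is triangular. Thus $\mathcal L_k$ has index zero.

The derivative $\mathcal L$ at any point $(k,u,\eta)$ is elliptic. On functions supported in $\{t\ge R\}$, the norm of $\mathcal L-\mathcal L_k$ tends to zero as $R\to\infty$. A cutoff and Schauder estimates give
\[
\|f\|_{\E^2}\le C\|\mathcal Lf\|_{\E^0}+C\|f\|_{C^0(t\le 2R)}
\]
for large $R$. So $\mathcal L$ is semi-Fredholm, and its index is zero by continuity.
\end{proof}

When $u=\eta=0$, equation \eqref{q} becomes $\mathcal Sq+k^2q_{zz}=0$, where
\[
\mathcal S\phi=\omega^{-1}(\omega\phi')'+V\phi,\qquad \omega=\frac{\rho}{(\rho')^2},\qquad V=\frac{(m-1)^2}{r^2\rho'}>0 .
\]
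On functions regular at $t=0$, $\mathcal S$ is self-adjoint in $L^2(\omega\,dt)$. Since $V\to0$, its essential spectrum lies in $(-\infty,0]$. The weight $\omega$ is bounded, so a cutoff function $\phi$ of large width has $\int(V\phi^2-\phi'^2)\omega\,dt>0$. The top of the spectrum is therefore a simple eigenvalue $k_*^2>0$. Its eigenfunction $\phi_*$ is positive and decays exponentially. This defines the Gregory--Laflamme number $k_*$.

\begin{lemma}\label{ker}
{\rm (i)} The kernel of $\mathcal L_{k_*}$ is spanned by an element $(\phi_*,\psi_*)\cos z$. Its image under $\partial_k\mathcal L_k|_{k_*}$ is not in the range of $\mathcal L_{k_*}$.

{\rm (ii)} If $\ker\mathcal L_k$ has a nonzero element with $u_z\le0$ for $0<z<\pi$, then $k=k_*$.
\end{lemma}

\begin{proof}
Write $\mathcal L_k((\phi,\psi)\cos nz)=(f_1,f_2)\cos nz$ for $n\ge1$, and put
\[
\Gamma=\rho\big(m\phi'+m(r'/r)\phi-H(\psi+m\phi)\big).
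\]
Direct computation gives
\begin{equation}\label{lin}
(D-n^2k^2)\Gamma=\frac mr(r\rho f_1)'-\rho'f_2,\qquad
f_1=(\mathcal S-n^2k^2)\phi+\frac{2(m-1)}{r^2\rho'}\Gamma .
\end{equation}
As in Lemma \ref{red}, $\Gamma=0$ whenever the right side of the first equation vanishes.

A kernel element has mean zero. Each of its Fourier coefficients has $\Gamma=0$, so $\psi$ is determined by $\phi$, and $\mathcal S\phi=n^2k^2\phi$. A bounded solution of this equation decays exponentially, so it is zero or an eigenfunction. For $k=k_*$ only $n=1$ can occur. Conversely, if $\psi_*$ is defined from $\phi_*$ by $\Gamma=0$, then \eqref{lin} gives $f_1=f_2=0$. In (ii), the first Fourier coefficient of $u$ is nonnegative and nonzero. So it is a multiple of $\phi_*$ and $k=k_*$.

It remains to exclude $(f_1,f_2)=(\phi_*,\psi_*+2m\phi_*)$ with $n=1$, $k=k_*$. In that case the right side of the first equation in \eqref{lin} is the function $\Gamma$ of $(\phi_*,\psi_*)$, which is zero. Hence $(\mathcal S-k_*^2)\phi=\phi_*$. Pairing with $\phi_*$ gives a contradiction.
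\end{proof}

\section{Monotone solutions}

A solution is \emph{monotone} if $q<0$ for $t\ge0$ and $0<z<\pi$. By Lemma \ref{ker} and the Crandall--Rabinowitz theorem \cite{CR}, the non-uniform solutions near $(k_*,0,0)$ form a curve
\begin{equation}\label{curve}
k=k_*+o(1),\qquad (u,\eta)=s(\phi_*,\psi_*)\cos z+o(s),\qquad s\neq0 .
\end{equation}

\begin{lemma}\label{nodal}
{\rm (i)} Monotone solutions form an open subset of the set of solutions.

{\rm (ii)} The solutions \eqref{curve} are monotone for small $s>0$. For small $s<0$ they become monotone after the shift $z\mapsto z+\pi$.

{\rm (iii)} A limit of monotone solutions in $(0,\infty)\times(\E^2)^2$ is monotone or equals $(k_*,0,0)$.
\end{lemma}

\begin{proof}
Fix a solution. There is $R$ such that, for all nearby solutions, the positive function $\cos(\frac z2-\frac\pi4)$ is a strict supersolution of \eqref{q} on $\{t\ge R,\ 0\le z\le\pi\}$. Now $q$ vanishes at $z=0,\pi$ and at infinity. So if $q<0$ on $\{t\le R,\ 0<z<\pi\}$, the maximum principle shows that the solution is monotone.

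For a monotone solution, Hopf's lemma gives $q_z\ne0$ at $z=0,\pi$. The sign of $q$ on $\{t\le R\}$ is therefore stable under $C^1$ perturbations, which proves (i). The same holds for $-\phi_*\sin z$, which proves (ii).

A limit has $q\le0$ on the strip. By the strong maximum principle near the zeros of $q$, it is monotone or $q\equiv0$. In the latter case $\eta_z=0$ by \eqref{mixed}, so the limit is $(k,0,0)$. As $\mathcal L_k$ is Fredholm, the normalized solutions $(u,\eta)/\|(u,\eta)\|$ subconverge to a nonzero element of its kernel. Lemma \ref{ker} (ii) gives $k=k_*$.
\end{proof}

\begin{lemma}\label{length}
There is $C=C(m)$ such that every monotone solution satisfies $\operatorname{length}(\Hor)\le C\max_\Hor w$.
\end{lemma}

\begin{proof}
We claim that there is $l>1$ with the following property. If an arc of $\Hor\cap\{0\le z\le\pi\}$ starts at $x$, runs in the direction of increasing $z$ and has length $lw(x)$, then $w\le(1-1/l)w(x)$ at its end. Summing a geometric series then gives the lemma with $C=2l^2$.

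Suppose the claim fails. After rescaling we get arcs of length tending to infinity on which $w\to1$. Take Fermi coordinates along $\Hor$, centered at their midpoints, and give $\theta$ the period $2\pi$. By Lemma \ref{geom} (ii), the pulled back metrics subconverge smoothly on a tube of fixed radius. The limit is Ricci flat, hence analytic, and has $w=1$ on its axis.

In Fermi coordinates, the tangential Ricci equations determine the Taylor coefficients of the metric recursively from $w|_\Hor$. So the limit is the uniform string. That metric has $w\ge1$ and no focal points. Hence we can enlarge the tube repeatedly by a fixed amount, and the convergence holds on tubes of every radius.

On these tubes, normalize $A$ as in the limit. Take new coordinates $t,z$ given by $A=r'(t)$ and by a constant multiple of the closed form $w^m{*dA}$. They put the metrics in the form \eqref{ans} with $k=1$ and $u,\eta\to0$ locally. The new $q$ is a positive multiple of the old one, and satisfies \eqref{q}. It is negative on the tubes, because $z$ is constant on the gradient lines of $A$ and these descend to the arcs.

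By the Harnack inequality, multiples of $-q$ subconverge to a positive solution of $(\mathcal S+\partial_z^2)f=0$ on $\{t\ge0\}\times\R$. This forces $\mathcal S+\partial_z^2\le0$ on compactly supported functions. But the top of the spectrum of this operator is $k_*^2>0$, a contradiction.
\end{proof}

\section{Estimates on the end and compactness}

To \emph{normalize} a solution means to rescale $g_E$ so that $\max_\Hor w=1$, and to multiply $A$ by a constant so that $\theta$ has period $2\pi$. Then $|\nabla A|=1$ on $\Hor$. The next lemma assumes neither monotonicity nor a bound on the neck ratio.

\begin{lemma}\label{far}
Consider solutions whose normalized horizon length lies in a fixed compact subset of $(0,\infty)$. The following hold uniformly.

{\rm (i)} The normalized unit ball of $X$ at a maximum point of $w|_\Hor$ has volume at least $c$.

{\rm (ii)} The number $k$ and the normalizing factors lie in $[c,C]$.

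{\rm (iii)} For $t\ge C$ we have $|u|+|\eta|\le Cr^{-3/4}$ and $|\partial_t^i\partial_z^j(u,\eta)|\le C_{ij}r^{-i-j}$.
\end{lemma}

\begin{proof}
We work with the normalized metrics. The field $J=w^m\nabla A$ on $\Sigma$ has zero divergence, and its flux $\Phi=\int_\Hor w^m$ lies in $[c,C]$. The function $A$ and the primitive of $w^m{*dA}$, taken modulo $\Phi$, are global coordinates on $\Sigma$. On a small patch of fixed size at the maximum of $w|_\Hor$, they are $C^1$ close to Fermi coordinates, by Lemma \ref{geom} (ii). So this Fermi patch is embedded, which proves (i).

\emph{Step 1: decay of $a$.} Let $d$ be the distance to $\Hor$, so that $w\le1+d$. Bochner's formula for the harmonic function $\log A$ is
\begin{equation}\label{boch}
\tfrac12\Delta_E|a|^2=|\nabla^\Sigma a|^2+|a|^4+m\langle a,v\rangle^2 .
\end{equation}
The usual cutoff argument on balls of radius $d/2$ in the Ricci flat manifold $X$ gives $|a|\le C/d$.

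Let $0<\alpha<m$. At a critical point of $w^\alpha|a|$, take a frame of $\Sigma$ with first vector $a/|a|$. Then $\nabla_ia_1=-\alpha|a|v_i$, and harmonicity gives $\nabla_2a_2=-|a|(|a|+(m-\alpha)v_1)$. So \eqref{boch} yields
\[
\Delta_E\log(w^\alpha|a|)=(m-\alpha^2)v_1^2+\frac{\alpha(m-1)}{w^2}+\big(|a|+(m-\alpha)v_1\big)^2+|a|^2 .
\]
This is positive, since $v_1^2\le w^{-2}$ and $m-\alpha^2+\alpha(m-1)=(m-\alpha)(1+\alpha)$. For each solution $w^\alpha|a|\to0$ at infinity, so its maximum on $\{d\ge1\}$ is attained on $\{d=1\}$. Letting $\alpha\to m$ we get $|a|\le Cw^{-m}$ there. Interior estimates then give
\begin{equation}\label{adecay}
|\nabla^ja|\le C_jw^{-j}\min(w^{-m},d^{-1})\qquad\text{for }d\ge2 .
\end{equation}

\emph{Step 2: level curves of $w$.} By \eqref{ricS}, the trace-free part of $h|_{T\Sigma}$ is that of $-\nabla dA/(mA)$. Its trace is $(m-1)\tau-\langle a,v\rangle$. Hence on $\Sigma$
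\begin{equation}\label{hess}
w\nabla dw=\frac{m-1}2(1-W)g_\Sigma+O\big(\min(w^{1-m},w/d)\big).
\end{equation}
In particular the error is $O(d^{-1/2})$.

We claim that $W\ge\frac12$ when $d\ge d_0$, for a uniform $d_0$. Otherwise follow the downward gradient line of $w$, with arclength $s$, from a distant point $x$ where $W<\frac12$. As long as $\int ds/w\le6$, we have
\[
d\ge\max\big(d(x)-6w(x),\ e^{-6}w(x)-1\big),
\]
which is large. So \eqref{hess} gives $\frac{d}{ds}\sqrt W\le-1/(8w)$. The line then reaches a critical point off $\Hor$, contrary to Lemma \ref{geom} (iii). This proves the claim, and following gradient lines down also gives $d\le d_0+2w$.

Put $R=d_0+1$. For $w\ge R$, along gradient lines,
\[
\frac{d(1-W)}{dw}=-\frac{m-1}w(1-W)+O(w^{-m}).
\]
So $1-W=O(w^{-3/4})$. The level sets of $w$ are circles, with geodesic curvature $O(w^{-7/4})$ by \eqref{hess}. Their lengths $\ell(w)$ are thus comparable to each other, and $\ell(w)=\ell_\infty(1+O(w^{-3/4}))$.

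The set $\{R\le w\le3R\}\subset X$ is at bounded distance from the ball in (i). By volume comparison and Lemma \ref{geom} (ii), its volume is bounded above and its injectivity radius below. The level circles and the $\theta$-circles are not contractible in $\{w>R\}$. Hence $\ell$ and $A$ are bounded below on $\{w=2R\}$. The volume bound and \eqref{adecay} then bound them above. So $\ell_\infty$ and $A_\infty=\lim A$ lie in $[c,C]$.

\emph{Step 3: return to the coordinates.} We now have $|\nabla^jJ|\le C_jw^{-j}$ on the end. On a level circle with unit normal $\nu$, the normal component of $J$ has mean $\Phi/\ell$ and the tangential component has mean zero. Therefore
\[
J=\frac\Phi{\ell_\infty}\nu+O(w^{-3/4}),\qquad A_\infty-A=\frac{\Phi\, w^{1-m}}{(m-1)\ell_\infty}\big(1+O(w^{-3/4})\big).
\]
Before normalization we had
\[
A_\infty=1,\quad \ell_\infty=\frac{2\pi}k,\quad |J|=\frac{m-1}2e^{-\eta},\quad e^{(m-1)u}=w^{m-1}(1-A^2).
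\]
Comparing the limits at infinity gives (ii). It follows that $u,\eta=O(r^{-3/4})$ and that their $j$-th covariant derivatives are $O(r^{-j})$. The fields $\partial_t,\partial_z$ are $e^{\eta+mu}$ and $e^\eta/k$ times the unit vectors parallel and orthogonal to $J$. So their $j$-th derivatives are $O(r^{-j})$ too, and (iii) follows.
\end{proof}

\begin{prop}\label{cpt}
For each $\varepsilon_0>0$, the monotone solutions with $\varepsilon\ge\varepsilon_0$ form a precompact subset of $(0,\infty)\times(\E^2)^2$.
\end{prop}

\begin{proof}
First take any sequence as in Lemma \ref{far} with $\varepsilon\ge\varepsilon_0$. By Lemma \ref{geom}, the normalized metrics have $w\ge\varepsilon_0$ and bounded curvature. They do not collapse, so they subconverge smoothly.

In the limit, $A$ is a nonconstant solution of $\operatorname{div}(w^m\nabla A)=0$ on a surface. Hence $A<A_\infty$. Any critical point of $A$ would be isolated and of negative index, so it would persist along the sequence. Thus there is none. The coordinates $t,z$ therefore converge, and $u,\eta$ converge smoothly on compact sets.

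By Lemma \ref{far} (iii) and periodicity in $z$, the parts $\tilde u,\tilde\eta$ and their derivatives decay faster than any power of $r$. By interpolation, the $j$-th derivatives of $\bar u,\bar\eta$ are $O(r^{-j-2/3})$. These bounds are uniform, so the convergence holds in $\E^2$.

By Lemma \ref{length}, it remains to exclude monotone solutions whose normalized horizon length tends to zero. For these $\varepsilon\to1$, since $W<1$. Pass to the covers $(k/n,u(t,nz),\eta(t,nz))$, with $n\to\infty$ chosen so that the normalized length lies in $[1,2]$. By the first part, these subconverge to a solution independent of $z$, which is uniform. So the coefficients of \eqref{q} are uniformly controlled for the covers. But $q$ vanishes at infinity and on the boundary of a strip of width $\pi/n$. The maximum principle for narrow domains gives $q\equiv0$, a contradiction.
\end{proof}

\section{Singular warped products and proofs of theorems}

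\subsection{When the neck ratio tends to zero}

We use the following facts about noncollapsed limits of Ricci flat manifolds \cite{An,CC}. The regular points, those with a Euclidean tangent cone, form an open set on which the convergence is smooth. Every tangent cone is a metric cone over a connected space, and is itself such a limit.

\begin{lemma}\label{cone}
Let $Y$ be a noncollapsed pointed limit of rescaled manifolds $X_j$ coming from solutions. Then its singular set is $\{w=0\}$. Every tangent cone at a singular point is the cone of Theorem \ref{main2} {\rm (2)}.
\end{lemma}

\begin{proof}
After passing to a subsequence, the $1$-Lipschitz functions $w$ and the actions of $SO(m+1)$ converge. On $\{w>0\}$ the convergence is smooth by Lemma \ref{geom} (ii), and the limit is a warped product with fiber $\Sp^m$. Suppose that $w=0$ at a regular point. Then $X_j$ has arbitrarily small orbits in a region of bounded geometry. Their centers of mass are fixed points, whereas the action on $X_j$ has none. This proves the first assertion, which also applies to iterated tangent cones.

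Consider a tangent cone at a singular point. The group fixes the vertex, so $w$ is homogeneous of degree one. Suppose the cone has another singular point. Taking tangent cones repeatedly, we reach a singular cone $\R^i\times C(Q)$ with $i\ge1$, where the group acts trivially on $\R^i$, and $Q$ is smooth with $w>0$. Then $Q$ is a closed Einstein manifold of positive Ricci curvature. It is a warped product with fiber $\Sp^m$ and base of dimension $2-i$. For $i=1$ this contradicts Myers' theorem. For $i=2$, $Q$ is the unit sphere and the cone is not singular.

So the link of the original cone is a smooth warped product over a closed surface, with Einstein constant $m+1$. The surface is orientable, because $M$ is. Every closed two dimensional $m$-QE manifold has constant $w$ \cite{CSW}. Hence the link is the Einstein product of $\Sp^2$ and $\Sp^m$.
\end{proof}

\subsection{Proofs of Theorems}

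We use the global bifurcation theorem \cite[Theorem 4.3]{SW}, which rests on the degree of \cite{PR}. It says the following. Let $\mathcal F(k,x)$ be a smooth map between Banach spaces, defined on a connected open set $\mathcal O$, with $\mathcal F(k,0)=0$. Suppose that $\mathcal F_x$ is everywhere Fredholm of index zero, that $\ker\mathcal F_x(k_*,0)$ is spanned by $x_*\neq0$, and that $\mathcal F_{kx}(k_*,0)x_*$ is not in the range of $\mathcal F_x(k_*,0)$. Consider the closure in $\mathcal O$ of the zeros with $x\neq0$. Then its component containing $(k_*,0)$ is noncompact, or contains some $(k,0)$ with $k\ne k_*$.

\medskip
\noindent{\bf Proof of Theorem \ref{main1}.}
Lemmas \ref{fred} and \ref{ker} verify these hypotheses. Let $\mathcal C'$ be the resulting component; it is invariant under the shift $z\mapsto z+\pi$. By Lemma \ref{nodal}, the monotone solutions, their shifts and $(k_*,0,0)$ form an open and closed subset of $\mathcal C'$, hence all of it. So $\mathcal C'$ contains no other uniform solution, and it is noncompact.

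Let $\mathcal C$ consist of $(k_*,0,0)$ and the monotone elements of $\mathcal C'$. It is closed and noncompact. It is also connected, being the image of $\mathcal C'$ under the continuous map which shifts the remaining elements. By Proposition \ref{cpt}, $\inf_{\mathcal C}\varepsilon=0$. As $\varepsilon$ is continuous and equals $1$ at $(k_*,0,0)$, Lemma \ref{red} now gives everything except (3).

The sum of any two Ricci eigenvalues is positive by Lemma \ref{geom}. Along the closed geodesic $\Hor$ the function $w$ is not constant, so $Rc=mh$ is negative somewhere in the direction of $\Hor$.

Suppose there is a repeated eigenvalue on an open set. Since $g$ is analytic and not Einstein, \cite[Theorem 1.1]{KS} applies on a smaller open set. For $\lambda=0$ it leaves three possibilities.

In its family (2), $P$ has rank one, which contradicts $P>0$.

In its family (1) with nonconstant warping, $g$ is locally a cone, so there is a local field $\xi$ with $\nabla\xi=\mathrm{Id}$. By analyticity $\xi$ extends to the universal cover. That cover is complete, hence flat, which contradicts $T>0$.

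In the remaining cases $w$ and $W$ depend on a single coordinate, so $dw\wedge dW=0$ on $M$. Then $W$ is constant on each level circle of $w$ above $w_0=\max_\Hor w$. These constants tend to zero as the level decreases to $w_0$, because $(t,z)=(0,0)$ is a critical point. So $W=0$ at the point of $\{z=\pi\}$ where $w=w_0$. This point is not on $\Hor$, contrary to Lemma \ref{geom} (iii). \qed

\medskip
\noindent{\bf Proof of Theorem \ref{main2}.}
The normalized horizon length is at least $2(1-\varepsilon)$, since $W<1$. It is bounded above by Lemma \ref{length}. So Lemma \ref{far} applies. It gives a noncollapsed subsequential limit $Y$, and it gives (3).

The spheres over the neck $(t,z)=(0,\pi)$ stay at bounded distance and shrink to a point $y_0$ with $w(y_0)=0$. By Lemma \ref{cone}, $y_0$ is singular.

Let $y$ be any singular point. By Lemma \ref{cone}, $w(y)=0$ while $w>0$ on all small distance spheres about $y$. So $w$ has local minima in $X_j$ converging to $y$. By Lemma \ref{geom} (iii) and monotonicity, every local minimum lies over the neck. Hence $y=y_0$, which proves (1).

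The tangent cones are given by Lemma \ref{cone}. The horizon joins $y_0$ to a point where $w=1$, so its limit meets the link of each tangent cone. There the convergence is smooth, and the $\theta$-circle rotates the normal plane of the horizon. This action preserves the base of the warped product, so it is a rotation of $\Sp^2$. Its fixed set consists of two cones over $\Sp^m$ with a common vertex. This proves (2). \qed

\begin{thebibliography}{CSW}
\bibitem[AFT]{AFT} C. Amick, L. Fraenkel, J. Toland, \emph{On the Stokes conjecture for the wave of extreme form}, Acta Math. 148 (1982).
\bibitem[An]{An} M. Anderson, \emph{Convergence and rigidity of manifolds under Ricci curvature bounds}, Invent. Math. 102 (1990).
\bibitem[Be]{Be} A. Besse, \emph{Einstein Manifolds}, Springer, 1987.
\bibitem[Bo]{Bo} C. B\"ohm, \emph{Non-compact cohomogeneity one Einstein manifolds}, Bull. Soc. Math. France 127 (1999).
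\bibitem[Br]{Br} S. Brendle, \emph{Rotational symmetry of self-similar solutions to the Ricci flow}, Invent. Math. 194 (2013).
\bibitem[CSW]{CSW} J. Case, Y.-J. Shu, G. Wei, \emph{Rigidity of quasi-Einstein metrics}, Differential Geom. Appl. 29 (2011).
\bibitem[CC]{CC} J. Cheeger, T. Colding, \emph{On the structure of spaces with Ricci curvature bounded below I}, J. Differential Geom. 46 (1997).
\bibitem[Ch]{Ch} B.-L. Chen, \emph{Strong uniqueness of the Ricci flow}, J. Differential Geom. 82 (2009).
\bibitem[Co]{Co} S. Collingbourne, \emph{The Gregory--Laflamme instability of the Schwarzschild black string exterior}, J. Math. Phys. 62 (2021).
\bibitem[CR]{CR} M. Crandall, P. Rabinowitz, \emph{Bifurcation from simple eigenvalues}, J. Funct. Anal. 8 (1971).
\bibitem[De]{De} E. Delay, \emph{Symmetry breaking Poincar\'e--Einstein metrics and non-extendable boundary Killing fields}, arXiv:2611.30754.
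\bibitem[EL]{EL} R. Emparan, R. Luna, M. Mart\'inez, R. Suzuki, K. Tanabe, \emph{Phases and stability of non-uniform black strings}, JHEP 05 (2018).
\bibitem[GrL]{GrL} C. R. Graham, J. Lee, \emph{Einstein metrics with prescribed conformal infinity on the ball}, Adv. Math. 87 (1991).
\bibitem[GL]{GL} R. Gregory, R. Laflamme, \emph{Black strings and $p$-branes are unstable}, Phys. Rev. Lett. 70 (1993).
\bibitem[Gu]{Gu} S. Gubser, \emph{On non-uniform black branes}, Class. Quantum Grav. 19 (2002).
\bibitem[HO]{HO} T. Harmark, N. Obers, \emph{Black holes on cylinders}, JHEP 05 (2002).
\bibitem[KA]{KA} M. Kalisch, M. Ansorg, \emph{Pseudo-spectral construction of non-uniform black string solutions in five and six spacetime dimensions}, Class. Quantum Grav. 33 (2016).
\bibitem[KK]{KK} D.-S. Kim, Y. H. Kim, \emph{Compact Einstein warped product spaces with nonpositive scalar curvature}, Proc. Amer. Math. Soc. 131 (2003).
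\bibitem[KS]{KS} J. Kim, J. Shin, \emph{Three dimensional $m$-quasi Einstein manifolds with degenerate Ricci tensor}, arXiv:1712.03789.
\bibitem[Ko]{Ko} B. Kol, \emph{Topology change in general relativity, and the black-hole black-string transition}, JHEP 10 (2005); hep-th/0206220.
\bibitem[KW]{KW} B. Kol, T. Wiseman, \emph{Evidence that highly non-uniform black strings have a conical waist}, Class. Quantum Grav. 20 (2003).
\bibitem[La]{La} Y. Lai, \emph{A family of 3D steady gradient solitons that are flying wings}, J. Differential Geom. 126 (2024).
\bibitem[PR]{PR} J. Pejsachowicz, P. Rabier, \emph{Degree theory for $C^1$ Fredholm mappings of index 0}, J. Anal. Math. 76 (1998).
\bibitem[SW]{SW} J. Shi, X. Wang, \emph{On global bifurcation for quasilinear elliptic systems on bounded domains}, J. Differential Equations 246 (2009).
\bibitem[Wi]{Wi} T. Wiseman, \emph{Static axisymmetric vacuum solutions and non-uniform black strings}, Class. Quantum Grav. 20 (2003).
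\end{thebibliography}

\end{document}
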